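\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf{1}}

\title{Two-sided capacity bounds for hitting probabilities,\\
with applications to stochastic wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the probability that the solution of a system of stochastic wave equations hits a bounded set is comparable to the Bessel--Riesz capacity of that set. The noise is additive and white in time, with a Riesz covariance in space. The result holds in every spatial dimension for linear systems, and in dimensions $k\le3$ for systems with a Lipschitz drift. The upper bound comes from a general criterion that requires no Markov property. This criterion also characterizes the polar sets of fractional Brownian motion and settles a conjecture of Hakiki, Lee and Xiao on polarity of points.
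\end{abstract}

\section{Introduction}\label{s1}

Brownian motion hits a compact set with positive probability exactly when the set has positive capacity \cite{ka}. Similar characterizations are known for multiparameter processes with a Markovian structure \cite{fs}, for the Brownian sheet \cite{ks}, and for wave equations in spatial dimension one driven by space--time white noise \cite{dn}. In the absence of such structure, hitting probabilities have been bounded below by a capacity, but above only by a Hausdorff measure. This was done in \cite{x99} for fractional Brownian motion, in \cite{dkn} for heat equations, in \cite{blx} for anisotropic Gaussian fields, and by Dalang and Sanz-Sol\'e \cite{ds10,ds15} for wave equations.

These bounds do not decide whether a set with zero capacity and positive Hausdorff measure is hit. For a single point in the critical dimension, the answer has been found in many cases \cite{mt,dmx,hlx}. For general sets, the recent paper \cite{hlx} describes the problem as unresolved for Gaussian fields other than the Brownian sheet. The aim of the present paper is to close the gap.

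We consider the $\R^d$-valued solution of
\begin{equation}\label{eq}
\frac{\partial^2u}{\partial t^2}-\Delta u=b(u)+\sigma\dot F\quad\text{on }]0,T]\times\R^k,
\qquad u(0,\cdot)=\frac{\partial u}{\partial t}(0,\cdot)=0,
\end{equation}
where $\sigma$ is a constant invertible matrix. The $d$ components of the Gaussian noise $\dot F$ are independent, white in time and homogeneous in space. We work under the following hypothesis.
\begin{itemize}
\item[(H)] The spectral measure of the noise is $\mu(d\xi)=\|\xi\|^{\beta-k}d\xi$, with $\beta\in\,]0,2\wedge k[$. Either $b\equiv0$ and $k\ge1$ is arbitrary, or $k\le3$ and $b:\R^d\to\R^d$ is globally Lipschitz.
\end{itemize}
Set $\gamma=d-2(k+1)/(2-\beta)$, and let $I\subset\,]0,T]$ and $J\subset\R^k$ be compact sets of positive measure. For $b\equiv0$, the main result of \cite{ds10} is that
\begin{equation}\label{old}
c\,\Cp_\gamma(A)\le P\{u(I\times J)\cap A\ne\varnothing\}\le C\,\mathcal H_\gamma(A)
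\end{equation}
for Borel sets $A\subset[-N,N]^d$, where $\mathcal H_\gamma$ is Hausdorff measure. For smooth nonlinear coefficients and $k\le3$, bounds of this form were obtained in \cite{ds15}, with a loss in the dimension on both sides. We prove that, under (H),
\begin{equation}\label{new}
c\,\Cp_\gamma(A)\le P\{u(I\times J)\cap A\ne\varnothing\}\le C\,\Cp_\gamma(A),
\end{equation}
along with the corresponding bounds at a fixed time and at a fixed spatial position. For $b\equiv0$, the new assertion is the upper bound. For $b\not\equiv0$, we establish both bounds.

Section \ref{s2} contains a criterion, Theorem \ref{t-gen}, for a capacity upper bound that applies to arbitrary continuous random fields. Its starting point is the classical argument for Markov processes: after its first visit to $A$, the process charges the equilibrium measure of $A$. Two changes are needed. First, the future of the earliest hit need not be random given the whole past, and for the wave equation it is almost determined. We therefore condition separately for each parameter point, and only on a cone behind that point. Second, the conditional mean may carry the field away from $A$. We group the scales according to their contribution to the equilibrium potential, and show that this rarely affects most of the scales in a group.

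In Section \ref{s3}, we verify the criterion for a class of functionals of a Gaussian noise. For Gaussian fields, the main condition is local nondeterminism with respect to a single cone (Theorem \ref{t-gauss}). This yields the analogue of \eqref{new} for fractional Brownian motion and proves Conjecture 1.7 of \cite{hlx}.

Section \ref{s4} treats \eqref{eq}. The key tool is a family of Cameron--Martin shifts made of plane waves, an idea that comes from the proof of local nondeterminism by Lee and Xiao \cite{lx}. The bounds \eqref{new} are Theorems \ref{t-up} and \ref{t-low}.

Call $A$ \emph{polar} for $u$ if almost surely $u(t,x)\notin A$ for all $(t,x)\in\,]0,T]\times\R^k$. By \eqref{new}, a Borel set is polar if and only if $\Cp_\gamma(A)=0$. In particular, points are polar if and only if $d\ge2(k+1)/(2-\beta)$. The case of equality was left open in \cite{ds10}, and was proved in \cite{dmx} for $b\equiv0$ and $\beta\ge1$. Multiplicative noise is not treated here.

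\section{General results on hitting probabilities}\label{s2}

We write $\|\cdot\|$ for the Euclidean norm, $|B|$ for Lebesgue measure, $\#S$ for cardinality and $B_r(z)$ for an open Euclidean ball. The constants $c$ and $C$ may vary from one occurrence to the next. The capacity associated with a kernel $K$ is
\[
\Bigl[\inf_\nu\iint K(\|z-z'\|)\,\nu(dz)\nu(dz')\Bigr]^{-1},
\]
where $\nu$ ranges over the probability measures on $A$. It is denoted by $\Cp_\gamma(A)$ when $K(r)$ equals $r^{-\gamma}$, $\log(2+1/r)$ or $1$, according as $\gamma>0$, $\gamma=0$ or $\gamma<0$. On bounded sets, this agrees with the definition in \cite{ds10} up to constant factors.

Fix $\alpha_1,\dots,\alpha_m\ge1$. For $x,y\in\R^m$ and $r>0$, set
\[
\rho(x,y)=\max_j|x_j-y_j|^{1/\alpha_j},\qquad r^\alpha x=(r^{\alpha_1}x_1,\dots,r^{\alpha_m}x_m),\qquad Q=\sum_j\alpha_j.
\]
The size of the increments will be described by a nondecreasing function $\omega:\,]0,1]\to\,]0,\infty[$ such that, for some $0<H_-\le H_+$,
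\begin{equation}\label{gauge}
c\,(r/r')^{H_+}\le\omega(r)/\omega(r')\le C\,(r/r')^{H_-},\qquad0<r\le r'\le1.
\end{equation}
We set $\omega(0)=0$ and let $\Cp_\omega$ be the capacity associated with
\[
K_\omega(\varepsilon)=1+\int_0^1\frac{r^{Q-1}}{\omega(r)^d}\,\one_{\{\omega(r)>\varepsilon\}}\,dr,\qquad\varepsilon\ge0.
\]
Computing the integral shows that
\begin{equation}\label{power}
\Cp_\omega(A)\le C\,\Cp_{d-Q/H}(A)\qquad\text{when }\omega(r)=r^H.
\end{equation}

Let $\T\subset\R^m$ be a compact box of $\rho$-diameter at most $1$, let $I$ be a compact subset of its interior, and let $(v(x),\,x\in\T)$ be a continuous $\R^d$-valued process. Larger parameter sets are handled by a finite covering. Fix a closed convex cone $\cC\ne\R^m$ that is invariant under the maps $x\mapsto r^\alpha x$, and an interior point $e$ of $\cC$. The \emph{past of $s$ at scale $r$} is
\[
P(s,r)=\T\cap(s-r^\alpha e-\cC).
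\]

Choose $\kappa\in\,]0,1]$ so that the closed $\rho$-ball with center $e$ and radius $2\kappa$ lies in the interior of $\cC$. Let $U$ be the closed $\rho$-ball with center $2e$ and radius $\kappa$, and choose $\theta\in\,]0,\frac12]$ with $\theta(\rho(0,2e)+2\kappa)\le\kappa$. If $y,y'\in U$, $\rho(0,w)\le\kappa$ and $0<t\le\theta$, then
\begin{equation}\label{cone}
e-\theta^\alpha e,\quad y+w-e,\quad e-\theta^\alpha(y+w),\quad y-e-t^\alpha y'\quad\text{are interior points of }\cC,
\end{equation}
since each is within distance $2\kappa$ of $e$. Set
\[
r_n=r_0\theta^n,\qquad I_n=I+r_n^\alpha U,\qquad P_n(s)=P(s,r_n),
\]
where $r_0\le1$ is any number so small that $I_n$ and $I_n-r_n^\alpha e$ lie in $\T$ for all $n\ge1$. By \eqref{cone}, $P_{n-1}(s)\subset P_n(s)$. Finally, let $\omega_n$ be the power of $2$ in $[\omega(r_n),2\omega(r_n)[$. Let $\cD_n$ be the partition of $\R^d$ into half-open dyadic cubes of side $\omega_n$, and let $D_n(z)$ be the cube of $\cD_n$ that contains $z$.

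\begin{theorem}\label{t-gen}
Suppose that for each $n\ge1$ and $s\in I_n$ there are a $\sigma$-field $\cF_{s,n}$ and a random vector $\bar v_n(s)$ such that $\bar v_n(s)$ and the $v(x)$, $x\in P_n(s)$, are $\cF_{s,n}$-measurable. Assume the following, with constants that do not depend on the points or scales involved.
\begin{enumerate}
\item[(1)] For $x\in\T$, the vector $v(x)$ has a density bounded by $C(1+\|z\|)^{-d-1}$.
\item[(2)] For each $R>0$ there is $c_R>0$ such that, for all Borel sets $B$,
\[
P\{v(s)\in B\mid\cF_{s,n}\}\ge c_R\,\omega_n^{-d}\,|B\cap B_{R\omega_n}(\bar v_n(s))|.
\]
\item[(3)] There is $R_0>0$ with the following property. Let $S$ be a finite set of positive integers with largest element $l$, let $x\in I$ and $z\in\R^d$, and let $s_n\in x+r_n^\alpha U$ for $n\in S$. Let $\Omega(x,z,l)$ be the event that $\|v(y)-z\|\le\sqrt d\,\omega_l$ for some $y\in I$ with $\rho(x,y)\le r_l$. Then
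\[
E\Bigl[\one_{\Omega(x,z,l)}\Bigl(\frac1{\#S}\sum_{n\in S}\frac{\|\bar v_n(s_n)-z\|}{\omega_n}-R_0\Bigr)^+\Bigr]
\le\frac{C\,\omega_l^d}{(\#S)^5(1+\|z\|)^{d+1}}.
\]
\end{enumerate}
Then there is $C<\infty$ such that, for every Borel set $A\subset\R^d$,
\begin{equation}\label{upper}
P\{v(I)\cap A\ne\varnothing\}\le C\,\Cp_\omega(A).
\end{equation}
\end{theorem}

\begin{proof}
By Choquet's capacitability theorem \cite[Chapter III]{dm}, the left-hand side is the supremum of its values on compact subsets of $A$. The weights $\varpi=(1+\|z_0\|)^{-d-1}$ are summable over $z_0\in\mathbb Z^d$. It is therefore enough to prove \eqref{upper}, with $C\varpi$ in place of $C$, for a nonempty compact set $A\subset z_0+[0,1]^d$.

Fix $\varepsilon>0$. Lemma \ref{l-eq} below provides an integer $n_*$ and a measure $\nu$ of mass $\|\nu\|\le C\Cp_\omega(A)+\varepsilon$. Its density $f$ is constant on each cube of $\cD_{n_*}$ and vanishes on those that miss $A$, and
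\begin{equation}\label{pot}
\sum_{n=1}^{n_*}a_n(z)\ge1\quad\text{for all }z\in A,\qquad\text{where }a_n(z)=r_n^Q\omega_n^{-d}\,\nu(D_n(z)).
\end{equation}
We will show that $P\{v(I)\cap A\ne\varnothing\}\le C\varpi\|\nu\|$. No constant below depends on $A$, $z_0$ or $n_*$.

\smallskip
\emph{Step 1. A random variable with small mean.}
Let $\mathbb L=\lambda\mathbb Z^m$ and $\mathbb L_n(x)=\mathbb L\cap(x+r_n^\alpha U)$. Take $\lambda$ so small that
\begin{equation}\label{lattice}
\lambda^m\#(\mathbb L\cap\T)\le2|\T|,\qquad\lambda^m\#\mathbb L_n(x)\ge\tfrac12|U|\,r_n^Q\quad(x\in I,\ n\le n_*).
\end{equation}
Let $\Gamma_{s,n}$ be the event that $v(I\cap P_n(s))$ meets $A$ and $v(I\cap P_{n-1}(s))$ does not. It belongs to $\cF_{s,n}$, and for fixed $s$ these events are disjoint. Define
\[
Z=\lambda^m\sum_{n=1}^{n_*}\ \sum_{s\in\mathbb L\cap I_n}\one_{\Gamma_{s,n}}\,E[f(v(s))\mid\cF_{s,n}].
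\]
By hypothesis (1),
\begin{equation}\label{EZ}
E(Z)\le\lambda^m\sum_{s\in\mathbb L\cap\T}E[f(v(s))]\le C\varpi\|\nu\|.
\end{equation}

\emph{Step 2. Grouping the scales.}
Fix $z\in\R^d$. An index $n\le n_*$ has \emph{rank} $0$ if $a_n(z)>\frac12$, and rank $j\ge1$ if $2^{-j-1}<a_n(z)\le2^{-j}$. List the indices of rank $j$ in increasing order, and cut the list into consecutive groups of $\ell_j=\lceil2^{j/2}/8\rceil$ elements. Discard the last group if it is incomplete, and keep at most the first $2^j$ groups. We call the groups that remain the \emph{blocks} of $z$, and write $j(S)$ for the rank of a block $S$. We claim that
\begin{equation}\label{blocks}
\sum_{S\text{ block of }z}2^{-j(S)}\,\#S\ge\tfrac12\qquad\text{for all }z\in A.
\end{equation}
This is clear if there are $2^j$ blocks of some rank $j$. Otherwise, no index has rank $0$ and only incomplete groups were discarded. Their contribution to \eqref{pot} is at most $\sum_{j\ge1}2^{-j}(\ell_j-1)\le\frac18\sum_{j\ge1}2^{-j/2}<\frac12$, which proves the claim.

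For $j\ge0$ and $1\le i\le2^j$, let $\cD^{j,i}$ be the set of pairs $(l,D)$, with $D\in\cD_l$, such that the $i$th block of rank $j$ of the points of $D$ ends at $l$. This makes sense because $a_1,\dots,a_l$ are constant on $D$. For the same reason, the pair determines the block. For fixed $(j,i)$, the cubes that occur in $\cD^{j,i}$ are disjoint, and each satisfies
\begin{equation}\label{mass}
r_l^{-Q}\omega_l^d\le2^{j+1}\nu(D).
\end{equation}

\emph{Step 3. An exceptional event.}
For each $l$, fix a set $\mathcal N_l\subset I$ of at most $Cr_l^{-Q}$ points that is $\kappa r_l$-dense in $I$ for $\rho$. Let $(l,D)\in\cD^{j,i}$, let $S$ be its block, let $z_D$ be the center of $D$, and let $x\in\mathcal N_l$. Consider the event that $\Omega(x,z_D,l)$ occurs and
\begin{equation}\label{bad}
\frac1{\#S}\sum_{n\in S}\frac1{\#\mathbb L_n(x)}\sum_{s\in\mathbb L_n(x)}\frac{\|\bar v_n(s)-z_D\|}{\omega_n}>R_0+1.
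\end{equation}
Average hypothesis (3) over all $(s_n)\in\prod_{n\in S}\mathbb L_n(x)$. Since $t\mapsto(t-R_0)^+$ is convex and $\|z_D-z_0\|\le C$, this event has probability at most $C\varpi\,\omega_l^d\,\ell_j^{-5}$. Let $\Omega_*$ be the union of all these events. By \eqref{mass} and disjointness,
\begin{equation}\label{Pbad}
P(\Omega_*)\le C\varpi\sum_{j\ge0}\sum_{i=1}^{2^j}\sum_{(l,D)\in\cD^{j,i}}r_l^{-Q}\omega_l^d\,\ell_j^{-5}
\le C\varpi\|\nu\|\sum_{j\ge0}2^{2j}\,2^{-5j/2}\le C\varpi\|\nu\|.
\end{equation}

\emph{Step 4. The earliest hit.}
We show that $Z\ge c$ almost surely on $\{v(I)\cap A\ne\varnothing\}\setminus\Omega_*$. Since $\cC\ne\R^m$, there is a linear form that is positive on the interior of $\cC$. Fix an outcome in the event above, let $\tau$ minimize this form on the compact set $\{x\in I:v(x)\in A\}$, and put $z=v(\tau)$. The argument is pathwise, so $\tau$ need not be chosen measurably.

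Let $S$ be a block of $z$, of rank $j$ and ending at $l$. Put $D=D_l(z)$ and choose $x\in\mathcal N_l$ with $\rho(x,\tau)\le\kappa r_l$. For $n\in S$ and $s\in\mathbb L_n(x)$, we can write $s=\tau+r_n^\alpha(y+w)$ with $y\in U$ and $\rho(0,w)\le\kappa$. By \eqref{cone}, both
\[
(s-r_n^\alpha e)-\tau=r_n^\alpha(y+w-e)\quad\text{and}\quad
\tau-(s-r_{n-1}^\alpha e)=r_{n-1}^\alpha\bigl(e-\theta^\alpha(y+w)\bigr)
\]
are interior points of $\cC$. The first fact gives $\tau\in P_n(s)$. The second shows that the linear form is strictly smaller on $P_{n-1}(s)$ than at $\tau$. Hence $\Gamma_{s,n}$ occurs.

The event $\Omega(x,z_D,l)$ also occurs, so \eqref{bad} fails. Let $\pi_n$ be the proportion of points $s\in\mathbb L_n(x)$ with $\|\bar v_n(s)-z_D\|\le2(R_0+1)\omega_n$. By Markov's inequality, $\sum_{n\in S}\pi_n\ge\#S/2$. For such a point $s$, the cube $D_n(z)$ lies in $B_{R\omega_n}(\bar v_n(s))$ with $R=2(R_0+1+\sqrt d)$. Hypothesis (2) then gives
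\[
E[f(v(s))\mid\cF_{s,n}]\ge c_R\,\omega_n^{-d}\,\nu(D_n(z)).
\]
By \eqref{lattice}, the indices $n\in S$ contribute to $Z$ at least
\[
c\sum_{n\in S}\pi_n\,a_n(z)\ge c\,2^{-j-2}\,\#S.
\]
The blocks of $z$ are disjoint, so \eqref{blocks} yields $Z\ge c$.

It follows that $P\{v(I)\cap A\ne\varnothing\}\le P(\Omega_*)+E(Z)/c$. We conclude by \eqref{EZ} and \eqref{Pbad}, letting $\varepsilon\downarrow0$.
\end{proof}

It remains to construct $\nu$. The comparison between dyadic and Euclidean energies used here is a standard one; see \cite{bp,pp}.

\begin{lemma}\label{l-eq}
Let $A$ be a nonempty compact subset of a unit cube and let $\varepsilon>0$. There are $n_*\ge1$ and a measure $\nu$, carried by the cubes of $\cD_{n_*}$ that meet $A$ and uniform on each of them, such that \eqref{pot} holds and $\|\nu\|\le C\Cp_\omega(A)+\varepsilon$. The constant $C$ does not depend on $A$ or $\varepsilon$.
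\end{lemma}

\begin{proof}
Put $w_n=r_n^Q\omega_n^{-d}$. Among the probability measures of the stated form at level $L$, let $\nu_L$ minimize
\[
\sum_{n=1}^Lw_n\sum_{D\in\cD_n}\nu_L(D)^2,
\]
and let $e_L$ be the minimum. Since $A$ meets a bounded number of cubes of $\cD_1$, we have $e_L\ge c$. Moving a small amount of mass to a given cube cannot decrease the energy. Hence $\sum_{n\le L}w_n\nu_L(D_n(z))\ge e_L$ for $z\in A$. Thus $\nu_L/e_L$ satisfies \eqref{pot} with $n_*=L$ and has mass $1/e_L$. If $e_*=\sup_Le_L$ is infinite, the proof is complete.

Otherwise, a subsequence of $(\nu_L)$ converges weakly to a probability measure $\bar\nu$ on $A$. Two points at distance less than $\omega_n$ lie in equal or adjacent cubes of $\cD_n$, so
\[
\nu_L^{\otimes2}\{\|z-z'\|<\omega_n\}\le3^d\sum_{D\in\cD_n}\nu_L(D)^2.
\]
By lower semicontinuity, $\sum_nw_n\bar\nu^{\otimes2}\{\|z-z'\|<\omega_n\}\le3^de_*$. By \eqref{gauge},
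$K_\omega(t)\le C(1+\sum_nw_n\one_{\{t<\omega_n\}})$. Therefore the $K_\omega$-energy of $\bar\nu$ is at most $Ce_*$, and $1/e_*\le C\Cp_\omega(A)$. It suffices to choose $L$ with $e_L\ge e_*/2$.
\end{proof}

\section{Functionals of a Gaussian noise}\label{s3}

We keep the notation of Section \ref{s2}. Let $W=(W^1,\dots,W^d)$ consist of independent isonormal processes on a real separable Hilbert space $\HH$. For a unit vector $\varphi\in\HH$, let $\cG_\varphi$ be the completed $\sigma$-field generated by the $W(\psi)$ with $\psi\perp\varphi$. The standard Gaussian vector $W(\varphi)$ is independent of $\cG_\varphi$.

We say that $\varphi$ \emph{steers} a random vector $V$ at rate $\lambda>0$ if $V=\Psi(W(\varphi))$, where $\Psi:\R^d\to\R^d$ is a $\cG_\varphi$-measurable random map such that
\[
\|\Psi(y)-\Psi(y')-\lambda(y-y')\|\le\tfrac\lambda2\|y-y'\|,\qquad y,y'\in\R^d.
\]
Such a map is a bi-Lipschitz bijection. By a change of variables, the conditional density $\pi$ of $V$ given $\cG_\varphi$ satisfies
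\begin{equation}\label{dens}
c\lambda^{-d}e^{-C\|z-\Psi(0)\|^2/\lambda^2}\le\pi(z)\le C\lambda^{-d}e^{-c\|z-\Psi(0)\|^2/\lambda^2},
\end{equation}
with constants that depend only on $d$.

The next condition, on a family $(g_x,\,x\in\T)$ in $\HH$, bounds the increments and makes increments at different scales weakly correlated.
\begin{itemize}
\item[(G)] There is $\eta>0$ such that, whenever $\rho(x,y)\le r\le r'\le1$ and $\rho(x',y')\le r'$,
\[
|\langle g_x-g_y,\,g_{x'}-g_{y'}\rangle|\le C\,(r/r')^\eta\,\omega(r)\,\omega(r').
\]
\end{itemize}

\begin{theorem}\label{t-noise}
Assume that $\sup_{x\in\T}E\|v(x)\|^q<\infty$ for all $q\ge1$, and that the following conditions hold.
\begin{enumerate}
\item[(a)] There are a finite measure $\Lambda$ on a compact metric space $\Theta$ and a jointly continuous field $X_\vartheta(x)=W(g_{\vartheta,x})$, $(\vartheta,x)\in\Theta\times\T$, such that {\rm(G)} holds uniformly in $\vartheta$ and, for all $x,y\in\T$,
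\[
\|v(x)-v(y)\|\le C\omega(\rho(x,y))+\int_\Theta\|X_\vartheta(x)-X_\vartheta(y)\|\,\Lambda(d\vartheta).
\]
\item[(b)] For each $x\in\T$, some unit vector steers $v(x)$ at a rate in $[c,C]$.
\item[(c)] For $n\ge1$ and $s\in I_n$, there is a unit vector $\varphi_{s,n}$ that steers $v(s)$ at a rate in $[c\omega_n,C\omega_n]$, and the $v(x)$, $x\in P_n(s)$, are $\cG_{\varphi_{s,n}}$-measurable. Moreover, for some $\eta>0$,
\[
|\langle\varphi_{s,n},\varphi_{s',n'}\rangle|\le C\theta^{\eta|n-n'|}
\]
whenever $x\in I$, $s\in x+r_n^\alpha U$ and $s'\in x+r_{n'}^\alpha U$.
\end{enumerate}
Then \eqref{upper} holds for every Borel set $A\subset\R^d$.
\end{theorem}

\begin{proof}
We apply Theorem \ref{t-gen} with $\cF_{s,n}=\cG_{\varphi_{s,n}}$, taking for $\bar v_n(s)$ the value at $0$ of the map given by (c). Hypothesis (2) follows from \eqref{dens}. For the map $\Psi$ given by (b), we have $\|\Psi(0)\|\le\|v(x)\|+C\|W(\varphi)\|$. So $\Psi(0)$ has bounded moments of all orders, and \eqref{dens} also gives hypothesis (1).

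We turn to hypothesis (3). Put $\ell=\#S$ and
\begin{align*}
Y&=\omega_l^{-1}\int_\Theta\ \sup_{y\in\T:\,\rho(x,y)\le r_l}\|X_\vartheta(y)-X_\vartheta(x)\|\,\Lambda(d\vartheta),\\
\Phi&=\frac Y\ell+\frac1\ell\sum_{n\in S}\Bigl(\|W(\varphi_{s_n,n})\|+\omega_n^{-1}\int_\Theta\|X_\vartheta(s_n)-X_\vartheta(x)\|\,\Lambda(d\vartheta)\Bigr).
\end{align*}
We have $\|\bar v_n(s_n)-v(s_n)\|\le C\omega_n\|W(\varphi_{s_n,n})\|$ and $\rho(s_n,x)\le r_{n-1}$. Also $\sum_{n\le l}\omega_l/\omega_n\le C$ by \eqref{gauge}. Hence, by (a), on the event $\Omega(x,z,l)$,
\begin{equation}\label{onOmega}
\|v(x)-z\|\le C_1\omega_l(1+Y),\qquad\frac1\ell\sum_{n\in S}\frac{\|\bar v_n(s_n)-z\|}{\omega_n}\le C_1(1+\Phi).
\end{equation}

Both $Y$ and $\Phi$ are continuous seminorms of a Gaussian element. By (G) and Dudley's entropy bound \cite[Chapter 11]{lt},
\[
E(Y)\le C\omega_l^{-1}\sum_{i\ge0}\sqrt{1+i}\ \omega(2^{-i}r_l)\le C,
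\]
and so $E(\Phi)\le C_2$. Now replace each $W^i$ by $W^i+\langle\cdot,\psi^i\rangle$, where $\psi=(\psi^i)\in\HH^d$. By (G), this changes $Y$ by at most $C\|\psi\|$. By (c) and (G), the Gram matrices of the families
\[
(\varphi_{s_n,n})_{n\in S}\quad\text{and}\quad\bigl(\omega_n^{-1}(g_{\vartheta,s_n}-g_{\vartheta,x})\bigr)_{n\in S}
\]
have entries bounded by $C\theta^{\eta|n-n'|}$, and hence have bounded operator norms. The Cauchy--Schwarz inequality then shows that $\Phi$ changes by at most $C\ell^{-1/2}\|\psi\|$. The Gaussian concentration inequality \cite[Chapter 7]{le} bounds by $e^{-t^2/(2\varsigma^2)}$ the probability that a seminorm with Lipschitz constant $\varsigma$ exceeds its mean by $t$. Thus $Y$ and $\sqrt\ell\,(\Phi-C_2)^+$ have bounded moments of all orders.

Let $\varphi$ and $\Psi$ be given by (b) at the point $x$, and put $\zeta=W(\varphi)$. Define $Y^0$ and $\Phi^0$ like $Y$ and $\Phi$, but with $W-\langle\cdot,\varphi\rangle\zeta$ in place of $W$. They are $\cG_\varphi$-measurable, and
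\[
|Y-Y^0|\le C\|\zeta\|,\qquad|\Phi-\Phi^0|\le C\ell^{-1/2}\|\zeta\|.
\]
So $Y^0$ and $\Xi=\sqrt\ell\,(\Phi^0-C_2)^+$ also have bounded moments of all orders. Take $R_0=C_1(2+C_2)$. Since $(t-1)^+\le(t^+)^{10}$, the positive part in hypothesis (3) is, on $\Omega(x,z,l)$, at most
\[
C_1(\Phi-C_2-1)^+\le C\ell^{-5}(\Xi+\|\zeta\|)^{10}.
\]
Let $i\ge1$. On $\Omega(x,z,l)\cap\{i-1\le\|\zeta\|<i\}$, \eqref{onOmega} gives $\|\Psi(\zeta)-z\|\le C\omega_l(Y^0+i)$. This confines $\zeta$ to a $\cG_\varphi$-measurable set of volume at most $C\omega_l^d(Y^0+i)^d$. It also forces $1+\|z\|\le C(\|\Psi(0)\|+Y^0+i)$. Conditioning on $\cG_\varphi$, we find that the expectation in hypothesis (3) is at most
\[
\frac{C\omega_l^d}{\ell^5(1+\|z\|)^{d+1}}\sum_{i\ge1}e^{-(i-1)^2/2}\,E\bigl[(\Xi+i)^{10}(\|\Psi(0)\|+Y^0+i)^{2d+1}\bigr].
\]
The series is bounded by a constant, as required.
\end{proof}

For Gaussian fields, the hypotheses take a familiar form.

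\begin{theorem}\label{t-gauss}
Let $v$ be a continuous centered Gaussian field with i.i.d.\ components and $\inf_{x\in\T}\Var v_1(x)>0$. Suppose that $g_x=v_1(x)$ satisfies {\rm(G)} in $L^2(P)$, and that for all $s\in\T$ and all small $r$,
\begin{equation}\label{lnd}
\Var\bigl(v_1(s)\mid v_1(x),\ x\in P(s,r)\bigr)\ge c\,\omega(r)^2.
\end{equation}
Then \eqref{upper} holds for every Borel set $A\subset\R^d$.
\end{theorem}

\begin{proof}
Write $v(x)=W(g_x)$, where $\HH$ is the closed span of the $g_x$. Condition (a) of Theorem \ref{t-noise} holds with $\Theta$ a single point, and (b) holds with $\varphi=g_x/\|g_x\|$.

For (c), let $\varphi_{s,n}$ be the normalized component of $g_s$ orthogonal to $\{g_x:x\in P_n(s)\}$. It steers $v(s)$ at a rate equal to the norm of this component. That norm is at least $c\omega_n$ by \eqref{lnd}. It is at most $C\omega_n$ by (G), because $s-r_n^\alpha e\in P_n(s)$. Let $s,s'$ be as in (c), with $n'>n$. The last point in \eqref{cone} shows that $s'\in P_n(s)$, and therefore $P_{n'}(s')\subset P_n(s)$. Thus $\varphi_{s',n'}$ lies in the closed span of $\{g_x:x\in P_n(s)\}$ and is orthogonal to $\varphi_{s,n}$.
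\end{proof}

In examples, (G) follows from a spectral bound. Put $\mathsf m_r(\xi)=\min(1,r\|\xi\|)$.

\begin{lemma}\label{l-spec}
Suppose that $H_+<1$ in \eqref{gauge}. Suppose also that some measure $\mu_0$ on a Euclidean space satisfies $\int\mathsf m_r^2\,d\mu_0\le C\omega(r)^2$ for $r\le1$, and
\[
|\langle g_x-g_y,\,g_{x'}-g_{y'}\rangle|\le C\int\mathsf m_{\rho(x,y)}\,\mathsf m_{\rho(x',y')}\,d\mu_0.
\]
Then {\rm(G)} holds.
\end{lemma}

\begin{proof}
Let $r\le r'$ and $t=\sqrt{rr'}$. Considering $\|\xi\|\le1/t$ and $\|\xi\|>1/t$ separately, we get $\mathsf m_r\mathsf m_{r'}\le(r/t)\,\mathsf m_t\mathsf m_{r'}+\mathsf m_r\mathsf m_t$. By the Cauchy--Schwarz inequality and \eqref{gauge},
\[
\int\mathsf m_r\mathsf m_{r'}\,d\mu_0\le C\Bigl[\frac rt\,\omega(t)\omega(r')+\omega(r)\omega(t)\Bigr]
\le C\Bigl[\Bigl(\frac rt\Bigr)^{1-H_+}+\Bigl(\frac t{r'}\Bigr)^{H_-}\Bigr]\omega(r)\omega(r').
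\]
This is (G) with $\eta=\frac12\min(H_-,1-H_+)$.
\end{proof}

\begin{cor}\label{c-stat}
Let $v$ be a continuous centered Gaussian field on $\R^m$ with i.i.d.\ components, such that $v(0)=0$, $\Var v_1(x)>0$ for $x\ne0$, and
\[
E\bigl[(v_1(x)-v_1(y))^2\bigr]=\int|e^{i\xi\cdot(x-y)}-1|^2\,\mu_0(d\xi)
\]
for a symmetric measure $\mu_0$. Let $\omega$ be positive, continuous, nondecreasing and regularly varying at $0$ with index in $]0,1[$. Assume that for some $\delta_0>0$,
\begin{align*}
\Var v_1(x)&\le C\omega(\|x\|)^2&&\text{if }\|x\|\le\delta_0,\\
\Var\bigl(v_1(s)\mid v_1(x),\ r\le\|x-s\|\le\delta_0\bigr)&\ge c\,\omega(r)^2&&\text{if }0<r\le\|s\|\wedge\delta_0.
\end{align*}
Then \eqref{upper} holds, with $Q=m$, for every compact set $I\subset\R^m\setminus\{0\}$. In particular, points are polar if $\int_{0^+}r^{m-1}\omega(r)^{-d}\,dr=\infty$.
\end{cor}

\begin{proof}
Take all $\alpha_j=1$ and cover $I$ by small boxes that avoid the origin. Potter's bounds \cite[Theorem 1.5.6]{bgt} give \eqref{gauge} with $H_+<1$. The function $\mathsf m_r(\xi)^2$ is at most a constant times the average of $1-\cos(\xi\cdot x)$ over $\|x\|\le r$. Hence $\int\mathsf m_r^2\,d\mu_0\le C\omega(r)^2$, and Lemma \ref{l-spec} gives (G). Condition \eqref{lnd} holds with $\cC=\{x_1\ge0\}$ and $e=(1,0,\dots,0)$, so Theorem \ref{t-gauss} applies. If the integral diverges, then $K_\omega(0)=\infty$ and points have zero capacity.
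\end{proof}

\begin{rem}
(a) Under these assumptions, Hakiki, Lee and Xiao proved that divergence of the integral is necessary for polarity of points. They proved sufficiency when $\omega(r)=r^H(\log1/r)^a$, and conjectured it in general \cite[Theorem 1.6 and Conjecture 1.7]{hlx}. Corollary \ref{c-stat} proves the conjecture.

(b) Fractional Brownian motion $B^H:\R^m\to\R^d$, $0<H<1$, satisfies the assumptions with $\omega(r)=r^H$, by \cite{pitt}. Combining \eqref{power} with the known lower bound \cite{x99,blx}, we obtain
\[
c\,\Cp_{d-m/H}(A)\le P\{B^H(I)\cap A\ne\varnothing\}\le C\,\Cp_{d-m/H}(A)
\]
for every nondegenerate compact box $I\subset\,]0,\infty[^m$ and all Borel sets $A\subset[-N,N]^d$.

(c) Theorem \ref{t-gauss} also applies to the linear system $\partial_tv=\Delta v+\dot F$, $v(0,\cdot)=0$, with noise as in (H) or with $k=\beta=1$. Take $\alpha=(2,1,\dots,1)$, $\omega(r)=r^{1-\beta/2}$, $\cC=\{t\ge0\}$ and $e=(1,0)$. Given the noise up to time $t-r^2$, the variance of $v_1(t,x)$ is $cr^{2-\beta}$, which gives \eqref{lnd}. The increments in $(t,x)$ of $\one_{\{t'<t\}}e^{-i\xi\cdot x-(t-t')\|\xi\|^2}$ have $L^2(dt')$-norm at most $C\|\xi\|^{-1}\mathsf m_\rho(\xi)$, so Lemma \ref{l-spec} applies with $\mu_0=\|\xi\|^{-2}\mu$. The resulting upper bound is $C\Cp_{d-2(k+2)/(2-\beta)}(A)$.
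\end{rem}

\section{Hitting probabilities for the stochastic wave equation}\label{s4}

We assume (H) throughout this section and put $H=(2-\beta)/2$. An invertible linear map changes capacities by bounded factors. Replacing $u$ by $\sigma^{-1}u$, we may therefore suppose that $\sigma$ is the identity. Points of space--time are denoted by $p$ and $q$. We take all $\alpha_j=1$ and $\omega(r)=r^H$, and we solve the equation up to time $T+1$.

Let $\HH$ be the real Hilbert space of functions $\psi\in L^2([0,T+1]\times\R^k,dt\,\mu(d\xi))$ with $\psi(t,-\xi)=\overline{\psi(t,\xi)}$. For $b\equiv0$, the solution of \eqref{eq} in the sense of \cite{d99} is $X(p)=W(g_p)$, where
\[
g_{(t,x)}(t',\xi)=e^{-i\xi\cdot x}\,\frac{\sin((t-t')^+\|\xi\|)}{\|\xi\|}.
\]
This formula extends $X$ by $0$ to negative times. We have
\[
|g_p(t',\xi)-g_q(t',\xi)|\le C\|\xi\|^{-1}\mathsf m_{\rho(p,q)}(\xi),\qquad\int\mathsf m_r(\xi)^2\,\|\xi\|^{-2}\mu(d\xi)=Cr^{2H}.
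\]
By Lemma \ref{l-spec}, $(g_p)$ satisfies (G) uniformly on $]-\infty,T+1]\times\R^k$. In particular, we may take $X$ continuous.

For $k\le3$, the fundamental solution $G$ of the wave equation is a nonnegative measure carried by the forward light cone $\{\|x\|\le t\}$, with mass $t$ at time $t$. Let $f$ be continuous and vanish for $t\le0$. Picard iteration gives a unique continuous function $\cS f$ that vanishes for $t\le0$ and satisfies
\[
\cS f=f+G*\bigl(b(\cS f)-b(0)\bigr),
\]
where $*$ is space--time convolution. The continuous version of the solution of \eqref{eq} is
\[
u=\cS(X+f_b),\qquad f_b(t,x)=b(0)(t^+)^2/2.
\]
Let $L$ be the Lipschitz constant of $b$. Let $\Lambda_0$ be the restriction of $\sum_{j\ge1}L^jG^{*j}$ to $\Theta=\{\|x\|\le t\le T+1\}$, and let $\Lambda$ be the sum of $\Lambda_0$ and the unit mass at the origin. Since $G^{*j}\{t\le\varepsilon\}=\varepsilon^{2j}/(2j)!$,
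\begin{equation}\label{cosh}
\Lambda_0\{t\le\varepsilon\}\le\cosh(\varepsilon\sqrt L)-1.
\end{equation}
When $b\equiv0$, in any dimension, $\cS$ is the identity and $\Lambda_0=0$.

The next lemma is a pathwise form of the Gronwall argument in \cite[Section 2]{ds15}.

\begin{lemma}\label{l-comp}
For $f,f'$ as above,
\begin{align}
\|(\cS f-\cS f')-(f-f')\|&\le\Lambda_0*\|f-f'\|,\label{comp}\\
\|\cS f(p)-\cS f(q)\|&\le\int_\Theta\|f(p-\vartheta)-f(q-\vartheta)\|\,\Lambda(d\vartheta).\label{incr}
\end{align}
\end{lemma}

\begin{proof}
The function $D=\|\cS f-\cS f'\|$ satisfies $D\le\|f-f'\|+LG*D$. Iterating, we obtain $LG*D\le\Lambda_0*\|f-f'\|$, which gives \eqref{comp}. For \eqref{incr}, suppose that $p$ is not earlier than $q$, and apply \eqref{comp} at $p$ with $f'=f(\cdot-p+q)$. Then $\cS f'(p)=\cS f(q)$.
\end{proof}

Taking $f'=0$ in \eqref{comp} gives $\|u\|\le\Lambda*\|X+f_b\|$. So all moments of $u(p)$ are bounded in $p$.

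We now localize. Fix $\varepsilon>0$ with $\cosh(2\varepsilon\sqrt L)\le9/8$. A space--time box $\T$ will be called \emph{small} if its Euclidean diameter is at most $1$ and its time projection lies in an interval $[t_1,t_1+\varepsilon']$, where $0<\varepsilon'\le\varepsilon$ and $\varepsilon'<t_1\le T+1-\varepsilon'$. Every compact subset of $]0,T]\times\R^k$ is covered by the interiors of finitely many small boxes. Fix a small box $\T$; constants may depend on it. Choose a smooth function $\chi$ with values in $[0,1]$, equal to $0$ for $t\le t_1-\varepsilon'$ and to $1$ for $t\ge t_1$.

Fix also $\phi\in C_0^\infty(]-1,1[)$ with $0\le\phi\le1=\phi(0)$. For a unit vector $a\in\R^k$, let $\varsigma_a$ be the uniform probability measure on the cap $\Sigma_a=\{w\in\R^k:\|w\|=1,\ w\cdot a\ge\frac12\}$. For $p=(t,x)\in\T$ and $\delta\in\,]0,1]$, define
\[
h_{p,\delta,a}(t',x')=\chi(t')\int_{\Sigma_a}\phi\Bigl(\frac{t'-t+w\cdot(x'-x)}\delta\Bigr)\,\varsigma_a(dw).
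\]
Then $0\le h_{p,\delta,a}\le1=h_{p,\delta,a}(p)$. By \eqref{cosh},
\begin{equation}\label{small}
\Lambda_0*h_{p,\delta,a}\le\tfrac18\quad\text{on }\T.
\end{equation}

\begin{prop}\label{p-shift}
There is $\psi_{p,\delta,a}\in\HH$ such that $\langle\psi_{p,\delta,a},g_q\rangle=h_{p,\delta,a}(q)$ for all $q$, and the following hold.
\begin{enumerate}
\item[(i)] The unit vector $\varphi_{p,\delta,a}=\psi_{p,\delta,a}/\|\psi_{p,\delta,a}\|$ steers $u(p)$ at the rate $1/\|\psi_{p,\delta,a}\|$, which lies in $[c\delta^H,C\delta^H]$.
\item[(ii)] If $\delta\le\delta'$, then $|\langle\varphi_{p,\delta,a},\varphi_{p',\delta',a}\rangle|\le C(\delta/\delta')^{1+H}$.
\item[(iii)] Let $\cC_a=\{(t,x):t+w\cdot x\ge0\text{ for all }w\in\Sigma_a\}$. Suppose that $e=(t_e,x_e)$ satisfies $t_e+w\cdot x_e\ge1$ for all $w\in\Sigma_a$. Then $u(q)$ is $\cG_{\varphi_{p,\delta,a}}$-measurable for every $q\in p-\delta e-\cC_a$.
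\end{enumerate}
\end{prop}

\begin{proof}
We drop the subscripts. Insert $\phi(y/\delta)=\frac\delta{2\pi}\int\hat\phi(\delta r)e^{iry}\,dr$ in the definition of $h$ and put $\xi=rw$. This gives
\[
h(t',x')=\chi(t')\int e^{i\xi\cdot x'}\,\tilde h(t',\xi)\,d\xi,\qquad
\tilde h(t',\xi)=\tilde h_+(\xi)e^{it'\|\xi\|}+\tilde h_-(\xi)e^{-it'\|\xi\|},
\]
where $\tilde h_-(-\xi)=\overline{\tilde h_+(\xi)}$ and $|\tilde h_\pm(\xi)|\le C\delta\,|\hat\phi(\delta\|\xi\|)|\,\|\xi\|^{1-k}$. Set
\[
\psi=\|\xi\|^{k-\beta}\,(\partial_{t'}^2+\|\xi\|^2)(\chi\tilde h)=\|\xi\|^{k-\beta}\,(\chi''\tilde h+2\chi'\partial_{t'}\tilde h).
\]
Since $\hat\phi$ is bounded and rapidly decreasing and $\beta<2$, we have for $\delta\le\delta'\le1$
\begin{equation}\label{gram}
|\langle\psi_{p,\delta,a},\psi_{p',\delta',a}\rangle|\le C\delta\delta'\int_0^\infty r^{1-\beta}(1+r)^2\,|\hat\phi(\delta'r)|\,dr\le C\delta\,(\delta')^{-1-2H}.
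\end{equation}
The same estimate shows that $\psi\in\HH$ and $\|\psi\|\le C\delta^{-H}$. The function $\chi\tilde h$ vanishes near $t'=0$, so Duhamel's formula gives $\langle\psi,g_q\rangle=h(q)$. Moreover,
\[
1=h(t,x)-h(t-\delta,x)\le\|\psi\|\,\|g_{(t,x)}-g_{(t-\delta,x)}\|\le C\delta^H\|\psi\|.
\]
Thus $\lambda=1/\|\psi\|$ lies in $[c\delta^H,C\delta^H]$, and (ii) follows from \eqref{gram}.

Write $X=X^0+\lambda h\,W(\varphi)$. The field $X^0$ is continuous and $\cG_\varphi$-measurable. By \eqref{comp} and \eqref{small}, the map $\Psi(y)=\cS(X^0+f_b+\lambda hy)(p)$ satisfies
\[
\|\Psi(y)-\Psi(y')-\lambda(y-y')\|\le\tfrac\lambda8\|y-y'\|.
\]
Since $u(p)=\Psi(W(\varphi))$, this proves (i).

Finally, $h$ vanishes on $p-\delta e-\cC_a$. The convex cone $\cC_a$ contains the forward light cone, so this set contains the backward light cone of each of its points. For $q$ in this set, \eqref{comp} gives $u(q)=\cS(X^0+f_b)(q)$, which proves (iii).
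\end{proof}

The same shifts give the density estimates needed for the lower bound.

\begin{prop}\label{p-dens}
Let $\T$ be a small box.
\begin{enumerate}
\item[(a)] For $p\in\T$, the density of $u(p)$ is bounded below on each compact set by a positive constant that does not depend on $p$.
\item[(b)] For distinct $p,q\in\T$, the vector $(u(p),u(q))$ has a density bounded by
\[
\frac C{\|p-q\|^{Hd}}\exp\Bigl(-\frac{c\,\|z_1-z_2\|^2}{\|p-q\|^{2H}}\Bigr),\qquad z_1,z_2\in\R^d.
\]
\end{enumerate}
\end{prop}

\begin{proof}
For (a), apply \eqref{dens} and Proposition \ref{p-shift}(i) with $\delta=1$, and note that $E\|\Psi(0)\|\le E\|u(p)\|+C\le C$.

For (b), write $q-p=(\tau,x)$ and $\delta=\|p-q\|/2$. Choose $a=\pm x/\|x\|$ with $\tau\,a\cdot x\ge0$, or any $a$ if $x=0$. Then $|\tau+w\cdot x|\ge|\tau|+\|x\|/2\ge\delta$ for $w\in\Sigma_a$. Put $h_1=h_{q,1,a}$ and $h_2=h_{p,\delta,a}$, and let $\psi_1,\psi_2$ be the corresponding elements of $\HH$. The matrix
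\[
M=\begin{pmatrix}h_1(p)&h_2(p)\\h_1(q)&h_2(q)\end{pmatrix}=\begin{pmatrix}h_1(p)&1\\1&0\end{pmatrix}
\]
has an inverse of norm at most $2$. In particular, $\psi_1$ and $\psi_2$ are linearly independent.

Projecting onto their span, we write $X=X^0+h_1\zeta_1+h_2\zeta_2$, where the $\R^{2d}$-valued Gaussian vector $(\zeta_1,\zeta_2)$ is independent of $X^0$. The Gram determinant of $(\psi_1,\psi_2)$ is at most $C\delta^{-2H}$. Hence the density of $(\zeta_1,\zeta_2)$ at $y=(y_1,y_2)$ is at most
\[
C\delta^{-Hd}e^{-\mathcal Q(y)/2},\qquad\text{where }\mathcal Q(y)=\sum_{i=1}^d\|y_1^i\psi_1+y_2^i\psi_2\|^2.
\]
Let $\Psi(y)=(\Psi_1(y),\Psi_2(y))$ be the pair of values of $\cS(X^0+f_b+h_1y_1+h_2y_2)$ at $p$ and $q$. By \eqref{comp} and \eqref{small}, $\Psi$ differs from the linear map $M\otimes\mathrm{Id}$ by a map with Lipschitz constant at most $\frac14$. So $\Psi$ is a bi-Lipschitz bijection whose inverse has Lipschitz constant at most $4$. Given $X^0$, the density of $(u(p),u(q))$ at $(z_1,z_2)=\Psi(y)$ is therefore at most $C\delta^{-Hd}e^{-\mathcal Q(y)/2}$.

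By \eqref{incr} and the bound $\|g_{p-\vartheta}-g_{q-\vartheta}\|\le C\delta^H$,
\[
\|z_1-z_2\|\le C\delta^H\bigl(1+Y^0+\mathcal Q(y)^{1/2}\bigr),\qquad
Y^0=\delta^{-H}\int_\Theta\|X^0(p-\vartheta)-X^0(q-\vartheta)\|\,\Lambda(d\vartheta).
\]
The increments of $X^0$ have smaller variances than those of $X$. By Jensen's inequality, $E\exp(c_0(Y^0)^2)\le C$ for some $c_0\in\,]0,\frac12]$. Since
\[
e^{-\mathcal Q(y)/2}\le e^{-c_0\mathcal Q(y)}\le C\exp\bigl(c_0(Y^0)^2-c\,\delta^{-2H}\|z_1-z_2\|^2\bigr),
\]
taking expectations proves (b).
\end{proof}

We now state the main results. Let $I\subset\,]0,T]$ and $J\subset\R^k$ be compact sets of positive Lebesgue measure, and let $t\in I$ and $x\in J$. We consider three parameter sets $\mathbb I$, of dimension $m$:
\[
\text{(1) }\ \mathbb I=I\times J,\ m=k+1;\qquad
\text{(2) }\ \mathbb I=\{t\}\times J,\ m=k;\qquad
\text{(3) }\ \mathbb I=I\times\{x\},\ m=1.
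\]

\begin{theorem}\label{t-up}
Assume {\rm(H)}. In each of the three cases, there is $C<\infty$ such that for every Borel set $A\subset\R^d$,
\[
P\{u(\mathbb I)\cap A\ne\varnothing\}\le C\,\Cp_{d-2m/(2-\beta)}(A).
\]
\end{theorem}

\begin{proof}
By a finite covering, we may replace $\mathbb I$ by a compact subset of $\mathbb I$ that lies in the interior of a small box. We apply Theorem \ref{t-noise} to the restriction of $u$ to this box or, in cases (2) and (3), to its section at the fixed time or position. Fix a unit vector $a\in\R^k$. Let $\cC$ be the intersection of $\cC_a$ with $\R^{1+k}$, $\{0\}\times\R^k$ or $\R\times\{0\}$, respectively. Take $e=(1,0)$ in cases (1) and (3), and $e=(0,2a)$ in case (2). Then $\cC$ is a closed convex cone, it is not the whole parameter space, and $e$ is an interior point. Also, $e$ satisfies the condition in Proposition \ref{p-shift}(iii).

The moments of $u$ are bounded. Condition (a) of Theorem \ref{t-noise} holds with $X_\vartheta(p)=X(p-\vartheta)$, by \eqref{incr} and because $f_b$ is Lipschitz. Condition (b) is Proposition \ref{p-shift}(i) with $\delta=1$. Condition (c) follows from parts (i)--(iii) of that proposition, with $\varphi_{s,n}=\varphi_{s,r_n,a}$. Since $Q=m$ and $m/H=2m/(2-\beta)$, the conclusion follows from \eqref{upper} and \eqref{power}.
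\end{proof}

\begin{theorem}\label{t-low}
Assume {\rm(H)} and fix $N>0$. In each of the three cases, there is $c>0$ such that for every Borel set $A\subset[-N,N]^d$,
\[
P\{u(\mathbb I)\cap A\ne\varnothing\}\ge c\,\Cp_{d-2m/(2-\beta)}(A).
\]
\end{theorem}

\begin{proof}
We use \cite[Theorem 2.1]{ds10}, which concerns a continuous field on a compact subset of $\R^m$ of positive measure. It states that if the one-point densities are bounded below as in Proposition \ref{p-dens}(a), and the two-point densities are bounded above as in Proposition \ref{p-dens}(b), then the probability of hitting a Borel set $A\subset[-N,N]^d$ is at least $c\,\Cp_{d-m/H}(A)$. It suffices to apply this to the intersection of $\mathbb I$ with a small box, chosen so that this intersection has positive $m$-dimensional measure.
\end{proof}

\begin{rem}
Let $\gamma=d-2(k+1)/(2-\beta)$.

(a) Since $\Cp_\gamma\le C\mathcal H_\gamma$, Theorem \ref{t-up} implies the upper bound in \eqref{old}. The improvement is strict for $\gamma\ge0$, because sets of finite $\mathcal H_\gamma$-measure have zero capacity (see \cite[Theorem 8.7]{ma} for $\gamma>0$). All such sets are therefore polar.

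(b) In the critical dimension $\gamma=0$, the two theorems show that the probability that $u(I\times J)$ meets $B_r(z)$ is of exact order $1/\log(1/r)$ as $r\downarrow0$, uniformly for $z$ in a bounded set.
\end{rem}

\end{document}
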